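\documentclass[oneside,reqno]{amsart}
\usepackage[totalheight=22.5 true cm, totalwidth=16 true cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prob}[theo]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\Aff}{\mathbb{A}^1}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pui}{\{\!\{\varepsilon\}\!\}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Hom}{\operatorname{Hom}}
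\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Regsing}{\operatorname{RegSing}}
\newcommand{\dR}{\mathrm{dR}}

\title[An algebraic proof of Riemann's existence theorem]{An algebraic proof of Riemann's existence theorem with applications to the Riemann-Hilbert correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Riemann's existence theorem implies that, over an algebraically closed field $k$ of characteristic zero, the \'etale fundamental group of a punctured projective line is generated by inertia generators whose only relation is that their product is one. It is a long-standing problem, going back to Grothendieck, to prove this without transcendental methods. We give an algebraic proof, based on formal patching and Sturm's theorem. It determines the fundamental groups of all curves over $k$. As an application, we give a purely algebraic proof of the Riemann-Hilbert correspondence on the punctured projective line, in the form conjectured by Bell and Wibmer, for every such field $k$.
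\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a smooth complex curve of genus $g$ with $n$ punctures, \emph{Riemann's existence theorem} identifies the finite \'etale covers with the finite topological covers. The \'etale fundamental group is therefore the profinite completion of
$$\Pi_{g,n}=\langle \alpha_1,\beta_1,\ldots,\alpha_g,\beta_g,\gamma_1,\ldots,\gamma_n\mid [\alpha_1,\beta_1]\cdots[\alpha_g,\beta_g]\gamma_1\cdots\gamma_n=1\rangle.$$
This conclusion is a statement about finite extensions of function fields, and it holds over every algebraically closed field $k$ of characteristic zero. Its proof, however, passes through the topology and analysis of the complex numbers. The following problem goes back to \cite[X.2.7]{SGA1}; see \cite[Problems 1.1 and 1.2]{LO}.

\begin{prob}[Grothendieck]\label{prob: G}
Determine the fundamental group of a curve by algebraic methods.
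\end{prob}

The essential case is $\PP\sm\{0,1,\infty\}$. To our knowledge, even the finite generation of its fundamental group has had no algebraic proof. N.~Borne and M.~Emsalem \cite{BE}, building on work of J.-P.~Serre, determined the maximal prosolvable quotient for affine curves as an abstract profinite group. M.~Lieblich and M.~Olsson \cite{LO} treated nilpotent and solvable quotients and the reduction to the thrice punctured line. The patching method of D.~Harbater \cite{Har} constructs covers with arbitrary group, but it needs additional branch points. It yields F.~Pop's \emph{half Riemann existence theorem} \cite{Pop}, a free quotient of rank $d$ when there are $2d$ branch points, and the freeness of the absolute Galois group of $k(x)$ (see \cite{HJ}).

In this article we solve Problem~\ref{prob: G}. The statement of the next theorem is classical, and our contribution is its algebraic proof.

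\begin{theo}[Theorem \ref{theo: RET} and Corollary \ref{cor: all curves}]\label{theo: intro RET}
Let $s_0,\ldots,s_d\in\PP(k)$ be distinct. Then $\pi_1(\PP_k\sm\{s_0,\ldots,s_d\})$ contains generators $\gamma_j$ of inertia groups at $s_j$ such that $\gamma_0\gamma_1\cdots\gamma_d=1$, and it is the free profinite group on $\gamma_1,\ldots,\gamma_d$. More generally, the fundamental group of a smooth curve over $k$ of genus $g$ with $n$ punctures is the profinite completion of $\Pi_{g,n}$.
\end{theo}

By \emph{algebraic} we mean the following. The proof does not involve the real or complex numbers, topological or semialgebraic coverings (as in \cite[Theorem 6.1]{HK}), or any statement transferred from $\CC$. The case of the line uses the Riemann-Hurwitz formula, the lemmas of Hensel and Abhyankar, purity of the branch locus, patching over formal power series, and the Artin-Schreier theory of real closed fields.

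\medskip

The same question arises for linear differential equations. Let $S\subseteq\PP(k)$ be non-empty. Let $\Regsing(k(x),S)$ be the tannakian category of regular singular differential modules over $k(x)$ with singularities in $S$, and let $\Gamma_S$ be its tannakian group. For $|S|=d+1$, J.~Bell and M.~Wibmer \cite[Conjectures 1.1 and 1.2]{BW} conjectured that this category is equivalent to the category $\Rep(F_d)$ of representations of the free group $F_d$. For $k=\CC$ this is the Riemann-Hilbert correspondence (see \cite{Wib} for infinite $S$), and they deduced the case of countable $k$ from it. In \cite[Section 5.6]{BW} they ask for a proof that is independent of the analytic correspondence and of the cardinality of $k$. Since the group of components of $\Gamma_S$ is the \'etale fundamental group, such a proof has to confront Problem~\ref{prob: G}. We obtain an algebraic proof of:

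\begin{theo}[Theorem \ref{theo: RH}]\label{theo: intro RH}
For every algebraically closed field $k$ of characteristic zero and every non-empty $S\subseteq \PP(k)$, the group $\Gamma_S$ is the free proalgebraic group on a set of cardinality $|S|-1$. In particular, if $|S|=d+1$ is finite, the tannakian categories $\Regsing(k(x),S)$ and $\Rep(F_d)$ are equivalent.
\end{theo}

The idea behind Theorem~\ref{theo: intro RET} is that half of Riemann's existence theorem for $2d$ points contains the whole theorem for $d+1$ points. Write $k=R(i)$ with $R$ real closed, choose $a_1<\ldots<a_d$ in $R$, and remove from the projective line the $2d$ points
$$a_1\pm it,\ \ldots,\ a_d\pm it\qquad (t>0).$$
The resulting curve is defined over a real closed field, so the rational point $\infty$ gives an involution $c$ in its arithmetic fundamental group. Let $Q$ be the quotient of that group by the normal closure of $c$. (For intuition only: over the real numbers, $Q$ belongs to the upper half plane with $d$ points removed.) We compute $Q$ twice by patching.
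\begin{itemize}
\item If $t$ is infinitely small, the points collide in conjugate pairs and $Q$ is free of rank $d$.
\item If $t$ is infinitely large, they form two conjugate clusters and $Q$ is the unknown group $\pi_1(\Aff_k\sm\{a_1,\ldots,a_d\})$.
\end{itemize}
No two points collide for a positive value of $t$, so Sturm's theorem forces the two answers to agree. The product relation comes from the centralizer of $c$.

The covers in the first computation are those of Harbater and Pop. The action of complex conjugation on covers with conjugate pairs of branch points was computed topologically by M.~Fried and P.~D\`ebes \cite{FD}. What is new here is the algebraic comparison with the second degeneration, which shows that every cover is obtained.

To pass from Theorem~\ref{theo: intro RET} to Theorem~\ref{theo: intro RH}, we characterize free proalgebraic groups by their group of components together with invariants that can be computed from the Riemann-Roch and residue theorems (Theorem~\ref{theo: characterization}). The use of Dynkin diagrams in this step follows V.~Drinfeld \cite{Dri}, and the treatment of the prounipotent radical is in the spirit of \cite{LM}. Equivariant connections are a standard tool in the inverse problem of differential Galois theory \cite{Hart}. We do not use the theorems of \cite{BW}.

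The article is organized as follows. Section~\ref{sec: patching} derives the standard results on degenerations that we need, so that their algebraic nature can be checked. Section~\ref{sec: RET} proves Theorem~\ref{theo: intro RET}. Section~\ref{sec: free} contains the characterization of free proalgebraic groups, and Section~\ref{sec: RH} applies it to $\Gamma_S$.

\medskip

{\bf Notation:} The field $k$ is always algebraically closed of characteristic zero. A \emph{cover} is a finite \'etale cover, and $\Cov(V)$ is the category of covers of a scheme or ring $V$. Base points are usually omitted, and subgroups of profinite groups are closed. For a field $\kappa$ of characteristic zero, $G_\kappa$ is its absolute Galois group and $\kappa\Pui=\bigcup_N\kappa((\eps^{1/N}))$. By Puiseux's theorem, $G_{\kappa\Pui}=G_\kappa$.

By the Riemann-Hurwitz formula, $\PP_k$ is simply connected and the connected covers of $k[z,z^{-1}]$ are obtained by extracting a root of $z$. Hence base change from $\kappa[z,z^{-1}]$ to $\kappa((z))$, or to $\kappa((z^{-1}))$, is an equivalence on covers.

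\section{Covers of degenerating curves}\label{sec: patching}

In this section we describe the fundamental group of a projective line whose punctures form clusters. The results are special cases of Grothendieck's specialization theorem and of the van Kampen theorem for semistable curves (cf.\ \cite{Sai}).

\subsection{Patching}
Let $\cX$ be a normal connected flat projective curve over a complete discrete valuation ring, with function field $F$ and closed fibre $Z$. Let $\mathcal{P}$ be a finite set of closed points of $Z$ that meets every irreducible component and contains all points where two components meet. For $P\in\mathcal P$ let $\widehat R_P$ be the complete local ring of $\cX$. For a connected component $U$ of $Z\sm\mathcal P$ let $\widehat R_U$ be the ring of formal functions along $U$. For a branch $\wp$ of $Z$ at $P$ let $\widehat R_\wp$ be the completed localization of $\widehat R_P$ at $\wp$. Write $F_P,F_U,F_\wp$ for the fraction fields.

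\begin{theo}[{\cite[Theorems 6.4 and 7.1]{HH}, \cite[Section 3]{HHK}}]\label{theo: HH}
Base change is an equivalence between the category of finite \'etale $F$-algebras and the category of systems of finite \'etale algebras $A_P/F_P$ and $A_U/F_U$, equipped with an isomorphism $A_P\otimes F_\wp\cong A_U\otimes F_\wp$ for every branch $\wp$ at $P$ lying on $U$.
\end{theo}

The proof of this theorem rests on the factorization of matrices of formal power series.

\subsection{Clusters of punctures}
Let $\kappa$ be a field of characteristic zero and let $P_1,\ldots,P_m$ ($m\geq0$) be distinct closed points of $\Aff_\kappa$. Let $\kappa_j$ be the residue field of $P_j$ and $\alpha_j\in\kappa_j$ the value of the coordinate $x$. Let $\cX$ be the blow-up of $\PP_{\kappa[[\eps]]}$ in the points $P_j$ of the closed fibre.

The closed fibre $Z$ of $\cX$ is reduced. It consists of $Z_0=\PP_\kappa$, with coordinate $x$, and the lines $Z_j=\PP_{\kappa_j}$, with coordinate $y=(x-\alpha_j)/\eps$. The complete local ring at the node $Z_0\cap Z_j$ is $\kappa_j[[u,v]]$, where $u=x-\alpha_j$, $v=1/y$ and $uv=\eps$.

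Let $\cD\subseteq\cX$ be a non-empty closed subscheme that is \'etale over $\kappa[[\eps]]$ and avoids the nodes. Let $X$ be the base change of $\cX\sm\cD$ to $\kappa\Pui$, and let $X_j$ be the complement in $Z_j$ of $\cD$ and the nodes. Put $E_j=\pi_1(\kappa_j[z,z^{-1}])$ for $1\le j\le m$. The substitutions $z\mapsto u$ and $z\mapsto 1/v$ identify $E_j$ with $G_{\kappa_j((u))}$ and $G_{\kappa_j((v))}$. So we have maps
\begin{equation}\label{eq: star}
\pi_1(X_0)\longleftarrow E_j\longrightarrow \pi_1(X_j)\qquad(1\le j\le m)
\end{equation}
onto decomposition groups at $P_j$ and at $y=\infty$ respectively.

\begin{prop}\label{prop: VK}
The group $\pi_1(X)$ is the colimit of \eqref{eq: star} in the category of profinite groups. Moreover:
\begin{enumerate}[\rm(i)]
\item An inertia group of $X_j$ at a point of $\cD$ maps onto an inertia group of $X$ at the corresponding point.
\item If $\infty\in X_0$, the sections $G_\kappa\to\pi_1(X_0)$ and $G_\kappa\to\pi_1(X)$ defined by $x=\infty$ are compatible up to conjugation.
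\item If $m=0$, the maps from $\pi_1(X)$ and $\pi_1(X_0)$ to $\pi_1(\cX\sm\cD)$ are isomorphisms.
\end{enumerate}
\end{prop}
\begin{proof}
Put $\tau=\eps^{1/N}$. The base change $\cX_N$ of $\cX$ to $\kappa[[\tau]]$ is normal, with closed fibre $Z$. Let $\mathcal C_N$ be the category of finite \'etale algebras over its function field that are unramified at all points of codimension one outside $\cD$. By Abhyankar's lemma, $\Cov(X)=\varinjlim_N\mathcal C_N$.

Apply Theorem~\ref{theo: HH} to $\cX_N$, with $\mathcal P$ consisting of the nodes and $Z\cap\cD$. The spectra of the rings $\widehat R_P$ and $\widehat R_U$ cover $\cX_N$ by regular morphisms, so the condition defining $\mathcal C_N$ can be tested on these rings. We determine the algebras that satisfy it.

For $U=X_j$, the ring $\widehat R_U$ is regular and $\tau$-adically complete. By purity and Hensel's lemma, reduction modulo $\tau$ identifies the unramified algebras with $\Cov(X_j)$. Likewise, the unramified $F_\wp$-algebras correspond to the covers of the residue field of $\widehat R_\wp$.

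For $P\in\cD$, we have $\widehat R_P=\kappa(P)[[s,\tau]]$, where $s$ is an equation of $\cD$. By purity and Abhyankar's lemma \cite[XIII.5.2, 5.3]{SGA1}, the relevant algebras form the category
$$\Cov(\widehat R_P[s^{-1}])\simeq\Cov(\kappa(P)[s,s^{-1}])\simeq\Cov\big(\kappa(P)((s))\big).$$
So the algebra at $P$ exists and is uniquely determined by the data on the branch at $P$.

At a node, $\widehat R_P=\kappa_j[[u,v,\tau]]/(uv-\tau^N)$. The regular ring $\kappa_j[[u^{1/N},v^{1/N}]]$, with $u^{1/N}v^{1/N}=\tau$, is a $\mu_N$-torsor over it away from the closed point. By purity, every unramified algebra is split by this torsor together with a finite extension of $\kappa_j$. So pullback along $z\mapsto u$ identifies the unramified algebras with the covers of $\kappa_j[z,z^{-1}]$ whose ramification indices divide $N$. Since $u^{1/N}=\tau/v^{1/N}$, this functor is isomorphic to pullback along $z\mapsto1/v$. Its reductions along the two branches are therefore the pullbacks to $\kappa_j((u))$ and $\kappa_j((v))$.

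In the limit over $N$, a cover of $X$ is thus the same as a family of covers of $X_0,\ldots,X_m$ together with, for each $j\geq1$, an isomorphism between the two resulting $E_j$-sets. As the diagram \eqref{eq: star} is a tree, this is a finite set with an action of the colimit.

Assertion (i) follows from the description at $P\in\cD$. Assertion (ii) holds because the section $x=\infty$ factors through $\widehat R_{X_0}$. If $m=0$, then $\mathcal C_N\simeq\Cov(X_0)$ for all $N$, and $\mathcal C_1=\Cov(\cX\sm\cD)$ by purity. This gives (iii).
\end{proof}

The case $m=0$ allows us to change the base field and to move the punctures.

\begin{cor}\label{cor: invariance}
Let $s_1,\ldots,s_d\in k$ be distinct. Base change to an algebraically closed extension of $k$ is an equivalence on covers of $\Aff_k\sm\{s_1,\ldots,s_d\}$. Up to isomorphism, the fundamental group of this curve, together with its classes of inertia groups at $\infty,s_1,\ldots,s_d$, depends only on $d$.
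\end{cor}
\begin{proof}
Base change is fully faithful because connected covers stay connected. A cover over an extension is defined over an algebraically closed field $k_1$ of finite transcendence degree over $k$. Embed $k_1$ into $k\Pui$ over $k$. By Proposition~\ref{prop: VK}(iii), the cover comes from $k$ after base change to $k\Pui$. By full faithfulness, this is already true over $k_1$.

Now replace $s_j$ by an indeterminate $t$ and work over $\overline{k(t)}$. For any $b\in k$ different from the other punctures, the embedding $t\mapsto b+\eps$ and Proposition~\ref{prop: VK} identify the resulting group and inertia classes with those for $s_j=b$. So the punctures can be moved one at a time, and in particular into $\Q$.
\end{proof}

\section{Riemann's existence theorem}\label{sec: RET}

In this section we prove Theorem~\ref{theo: intro RET}. We first treat the two degenerations and then compare them. By Corollary~\ref{cor: invariance} it suffices to consider one base field. So until Section~\ref{subsec: general} we assume that $k=R(i)$ with $R$ real closed; one may take for $R$ the real closure of $\Q$.

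\subsection{Involutions}
Let $V\subseteq\PP_R$ be open and non-empty. An ordering $\xi$ of $R(x)$ has a real closure, unique up to isomorphism. It therefore determines a conjugacy class $[\xi]$ of involutions in $\pi_1(V)$.

For $a\in R$ let $a^+$ and $a^-$ be the orderings in which $x-a$ is infinitely small and positive, respectively negative. Let $(-\infty)^+$ and $(+\infty)^-$ be the orderings with $x<R$, respectively $x>R$. If $\infty\in V$, the map $G_{R((1/x))}\to\pi_1(V)$ factors through $G_R$. In that case both orderings at infinity give the class of the involution defined by the rational point $\infty$.

The next lemma is a Galois theoretic form of Sturm's theorem.

\begin{lemma}\label{lemma: Sturm}
Let $-\infty\le a<b\le+\infty$ and assume that $V$ contains every $p\in R$ with $a<p<b$. Then $[a^+]=[b^-]$.
\end{lemma}
\begin{proof}
Consider a cover of $V$, with generic fibre the \'etale $R(x)$-algebra $A$. Over the real closure $R_\xi$ it becomes $R_\xi^{\,r}\times R_\xi(i)^{s}$. Here $r$ is both the number of fixed points of an element of $[\xi]$ on the geometric fibre and the signature at $\xi$ of the trace form of $A$.

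We claim that the signatures at $a^+$ and $b^-$ agree. Diagonalize the form over $R(x)$, and let $p_1<\ldots<p_l$ be the zeros and poles of the diagonal entries between $p_0=a$ and $p_{l+1}=b$. Monic irreducible polynomials over $R$ are linear or sums of two squares. So each entry has the same sign at $p_j^+$ and $p_{j+1}^-$. For $1\le j\le l$ the cover is \'etale at $p_j$, so the form has another diagonalization whose entries are units of the local ring at $p_j$. Hence its signatures at $p_j^-$ and $p_j^+$ agree. This proves the claim.

Let $\sigma\in[a^+]$ and $\sigma'\in[b^-]$. In a finite quotient $G$ of $\pi_1(V)$, they have the same number of fixed points on $G/\langle\sigma\rangle$ and on $G/\langle\sigma'\rangle$. So they are conjugate in $G$, and by compactness in $\pi_1(V)$.
\end{proof}

If $\zeta\in k$ is a root of unity, then $\zeta\bar\zeta$ is a positive root of unity in $R$, so $\bar\zeta=\zeta^{-1}$. Therefore $E=\pi_1(R[z,z^{-1}])$ is the profinite dihedral group $\Zh\rtimes\Z/2$. It is generated by its involutions. These form two conjugacy classes, which belong to the orderings with $z>0$ and $z<0$. We fix representatives $e^+$ and $e^-$. Then $e^+e^-\in\Zh\sm2\Zh$.

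We need one further explicit computation. Let $P$ be the closed point $y^2+1=0$ of $\Aff_R$.

\begin{lemma}\label{lemma: pair}
\begin{enumerate}[\rm(i)]
\item We have $\pi_1(\PP_R\sm P)=\Zh\times\Z/2$, where $\Zh$ is the inertia group at $P$.
\item Let $V=\Aff_R\sm P$ and map $E$ onto a decomposition group at $\infty$ in $\pi_1(V)$ via $z\mapsto y$. The quotient $B$ of $\pi_1(V)$ by the normal closure of the image of $E$ is isomorphic to $\Zh$, and the inertia groups at $P$ map onto $B$.
\item There is a $q\in\pi_1(V)$ with $qe^+q^{-1}=e^-$, and the image of any such $q$ generates $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $s=(y-i)/(y+i)$. The group in (i) is the Galois group of $\bigcup_Nk(s^{1/N})$ over $R(y)$. It contains the involution that conjugates $k$ and inverts every $s^{1/N}$. Since $\bar\zeta=\zeta^{-1}$, this involution commutes with the maps $s^{1/N}\mapsto\zeta s^{1/N}$. This proves (i). Killing the inertia at $\infty$ in $\pi_1(V)$ gives the group in (i), in which $e^\pm$ become the unique involution. This proves (ii).

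The element $q$ exists by Lemma~\ref{lemma: Sturm}, because $V$ contains all of $R$. Let $\ell$ be a prime and let $N$ be the kernel of $\pi_1(V)\to B/\ell B$. It corresponds to a map $C\to\PP_R$ of degree $\ell$, with $k(C)=k(s^{1/\ell})$, in which $\infty$ splits completely. So $C\cong\PP_R$, and the image of $E$ is a decomposition group in $N$ at one of the $\ell$ rational points above $\infty$.

Choose a coordinate $f$ on $C$ with its zero at this point and its pole at another point above $\infty$. Then $\sqrt f$ defines a character $N\to\{\pm1\}$ that is non-trivial on $\Zh\subseteq E$, and hence on $e^+e^-$. So $e^+$ and $e^-$ are not conjugate in $N$, and $q\notin N$. As $\ell$ was arbitrary, $q$ generates $B$.
\end{proof}

\subsection{Doubling the punctures}
Let $d\geq1$ and fix $a_1<\ldots<a_d$ in $R$. Let $X$ be the complement in $\PP_{R(t)}$ of the $d$ closed points
$$D_j\colon\ (x-a_j)^2+t^2=0.$$
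For $\theta\in\{\eps,\eps^{-1}\}$, let $X^\theta$ be the base change of $X$ along $R(t)\to R\Pui$, $t\mapsto\theta$. The rational point $x=\infty$ defines an involution $c\in\pi_1(X^\theta)$. We consider the following objects:
\begin{itemize}
\item the quotient $Q^\theta$ of $\pi_1(X^\theta)$ by the normal closure of $c$;
\item the conjugacy class $\mathcal I_j^\theta$ of the images in $Q^\theta$ of the inertia groups at $D_j$;
\item the image $C^\theta$ in $Q^\theta$ of the centralizer of $c$.
\end{itemize}
Replacing $c$ by a conjugate only replaces $C^\theta$ by a conjugate, which does not affect the statements below.

\subsection{The case $t=\eps$}
Here the punctures form $d$ conjugate pairs, and we obtain a free group.

\begin{prop}\label{prop: small}
The group $Q^\eps$ is the free profinite group on elements $\gamma_1,\ldots,\gamma_d$ such that $\gamma_j$ generates a member of $\mathcal I_j^\eps$ and $\gamma_1\cdots\gamma_d\in C^\eps$.
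\end{prop}
\begin{proof}
Apply Proposition~\ref{prop: VK} with $\kappa=R$ and $P_j=a_j$. In the coordinate $y=(x-a_j)/\eps$, the point $D_j$ is given by $y^2+1=0$. So $X_0=\PP_R\sm\{a_1,\ldots,a_d\}$, and for $j\geq1$ the curve $X_j$ is the curve $V$ of Lemma~\ref{lemma: pair}. We may take $c$ to come from $\pi_1(X_0)$.

Each $E_j$ is a copy of $E$, and its involutions $e_j^\pm$ map into the classes $[a_j^\pm]$ of $\pi_1(X_0)$. Put $e_0^+=e_{d+1}^-=c$. By Lemmas~\ref{lemma: Sturm} and~\ref{lemma: pair} there are $p_0,\ldots,p_d\in\pi_1(X_0)$ and $q_j\in\pi_1(X_j)$ with
$$p_je_{j+1}^-p_j^{-1}=e_j^+\quad(0\le j\le d),\qquad q_je_j^+q_j^{-1}=e_j^-\quad(1\le j\le d).$$
So in $\pi_1(X^\eps)$ all the $e_j^\pm$ are conjugate to $c$, and the element
$$w=p_0\,q_1\,p_1\cdots q_d\,p_d$$
commutes with $c$.

It follows that every $E_j$ has trivial image in $Q^\eps$. Since $\PP_k$ is simply connected, $\pi_1(X_0)$ is normally generated by the $E_j$, so it has trivial image too. Conversely, $c$ comes from $\pi_1(X_0)$. Hence $Q^\eps$ is the quotient of the colimit of \eqref{eq: star} by the normal closure of $\pi_1(X_0)$. This is the free profinite product of $d$ copies of the group $B\cong\Zh$ of Lemma~\ref{lemma: pair}.

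By that lemma, the $j$-th copy belongs to $\mathcal I_j^\eps$ and is generated by the image $\gamma_j$ of $q_j$. The image of $w$ is $\gamma_1\cdots\gamma_d$.
\end{proof}

\subsection{The case $t=\eps^{-1}$}
Here the punctures form two conjugate clusters, and we obtain the group we wish to compute.

\begin{prop}\label{prop: large}
There is an isomorphism from $Q^{1/\eps}$ to $\pi=\pi_1(\Aff_k\sm\{a_1,\ldots,a_d\})$ that maps $\mathcal I_j^{1/\eps}$ to the class of inertia groups at $a_j$ and $C^{1/\eps}$ into an inertia group at $\infty$.
\end{prop}
\begin{proof}
In the coordinate $x'=\eps x$ the punctures are $\pm i+\eps a_j$. Apply Proposition~\ref{prop: VK} with $\kappa=R$, $m=1$ and $P_1$ the point $x'^2+1=0$, so that $\kappa_1=k$. Then $X_1=\Aff_k\sm\{a_1,\ldots,a_d\}$, and $E_1\cong\Zh$ maps onto an inertia group $I\le\pi$ at $\infty$. By Lemma~\ref{lemma: pair}(i), $\pi_1(X_0)=E_1\times\langle c\rangle$. Thus $\pi_1(X^{1/\eps})$ is obtained from $\pi$ by adjoining $c$, subject only to the relations $c^2=1$ and $[c,I]=1$. In particular $Q^{1/\eps}=\pi$, and the inertia groups correspond.

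Let $\phi\colon\pi\to G$ be a finite quotient and let $b\in\mathbb F_2[G/\phi(I)]$ be the basis vector of the trivial coset. By the presentation just found, $\phi$ extends to a morphism
$$\pi_1(X^{1/\eps})\longrightarrow\mathbb F_2[G/\phi(I)]\rtimes G,\qquad c\mapsto b.$$
If $w$ commutes with $c$, its image in $G$ fixes $b$ and so lies in $\phi(I)$. As $\phi$ was arbitrary, $C^{1/\eps}\le I$.
\end{proof}

\subsection{Comparing the two cases}
The parameter $t$ can run through all positive values without a collision of punctures. This has the following consequence.

\begin{prop}\label{prop: compare}
There is an isomorphism $Q^\eps\to Q^{1/\eps}$ that maps $\mathcal I_j^\eps$ to $\mathcal I_j^{1/\eps}$ and $C^\eps$ to $C^{1/\eps}$.
\end{prop}
\begin{proof}
Put $K=R(t)$ and $\Pi=\pi_1(X_{\overline K},\infty)$. The point $\infty$ gives $\pi_1(X)=\Pi\rtimes G_K$. For each $j$, the action of $G_K$ preserves the set of inertia groups at the two points above $D_j$.

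Extend the embedding $t\mapsto\theta$ to $\overline K\to k\Pui$. By Corollary~\ref{cor: invariance} this identifies $\pi_1(X^\theta)$ with $\Pi\rtimes\langle c_\theta\rangle$, and $c$ with an involution $c_\theta\in G_K$. The involution $c_\eps$ belongs to the ordering $0^+$ of $K$, and $c_{1/\eps}$ belongs to $(+\infty)^-$.

Let $T$ be the open subset of the affine $t$-line over $R$ on which
$$\prod_{j\le l}\big((a_j-a_l)^2+4t^2\big)\neq0.$$
We claim that the action of $G_K$ on $\Pi$ factors through $\pi_1(T)$. Let $b\in T(k)$. An inertia group at $b$ is the image of $G_{k((\eps))}$ for the embedding $t\mapsto b+\eps$. The $2d$ points $a_j\pm ib$ are distinct, so the points $a_j\pm i(b+\eps)$ form a subscheme $\cD$ that is \'etale over $k[[\eps]]$. Consider the map
$$\Pi\rtimes G_{k((\eps))}=\pi_1(X_{k((\eps))})\longrightarrow\pi_1(\PP_{k[[\eps]]}\sm\cD).$$
It is injective on $\Pi$ by Proposition~\ref{prop: VK}(iii). It is trivial on $G_{k((\eps))}$, because $\infty$ extends to a $k[[\eps]]$-point. So $G_{k((\eps))}$ commutes with $\Pi$, which proves the claim.

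Every positive element of $R$ lies in $T$. By Lemma~\ref{lemma: Sturm} there is a $\sigma\in G_K$ such that $\sigma c_\eps\sigma^{-1}$ and $c_{1/\eps}$ have the same image in $\pi_1(T)$, and hence the same action on $\Pi$. So the automorphism $\sigma$ of $\Pi$ extends to an isomorphism
$$\Pi\rtimes\langle c_\eps\rangle\longrightarrow\Pi\rtimes\langle c_{1/\eps}\rangle,\qquad c_\eps\mapsto c_{1/\eps}.$$
It preserves the inertia groups at each $D_j$, so it induces the required isomorphism.
\end{proof}

\subsection{The general case}\label{subsec: general}
We return to an arbitrary $k$ and combine the three propositions.

\begin{theo}\label{theo: RET}
Let $s_0,\ldots,s_d\in\PP(k)$ be distinct. There are generators $\gamma_j$ of inertia groups at $s_j$ with $\gamma_0\gamma_1\cdots\gamma_d=1$ such that $\pi_1(\PP_k\sm\{s_0,\ldots,s_d\})$ is the free profinite group on $\gamma_1,\ldots,\gamma_d$.
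\end{theo}
\begin{proof}
For $d=0$ this is the Riemann-Hurwitz formula. For $d\geq1$, Corollary~\ref{cor: invariance} lets us assume that $k=R(i)$, $s_0=\infty$ and $s_j=a_j$. By Propositions~\ref{prop: small}, \ref{prop: large} and~\ref{prop: compare}, the group $\pi$ is free on generators $\gamma_1,\ldots,\gamma_d$ of inertia groups at $a_1,\ldots,a_d$, and $\gamma_1\cdots\gamma_d$ lies in an inertia group $I$ at $\infty$.

The morphism $\pi\to\Zh$ with $\gamma_1\mapsto1$ and $\gamma_j\mapsto0$ for $j>1$ sends this product to $1$. Its restriction to the procyclic group $I$ is surjective, hence bijective. So $\gamma_0=(\gamma_1\cdots\gamma_d)^{-1}$ generates $I$.
\end{proof}

Curves of higher genus now require only combinatorial group theory.

\begin{cor}\label{cor: all curves}
Let $C$ be a smooth connected projective curve of genus $g$ over $k$ and let $S\subseteq C(k)$ have $n\geq0$ elements. Then $\pi_1(C\sm S)$ is the profinite completion of $\Pi_{g,n}$, and the $\gamma_j$ generate inertia groups at the points of $S$.
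\end{cor}
\begin{proof}
Choose a finite map $f\colon C\to\PP$ and a set $B$ of $d+1\geq3$ points containing $f(S)$ and the branch points. By Theorem~\ref{theo: RET}, $\pi_1(C\sm f^{-1}(B))$ is the profinite completion of a subgroup $N$ of index $\deg f$ in $\Pi_{0,d+1}$. The $r$ points of $f^{-1}(B)$ correspond to the cycles of the standard generators on the cosets of $N$. The conjugates of powers of these generators that belong to the cycles generate the inertia groups.

By the Reidemeister-Schreier computation of \cite{HKS}, there is an isomorphism $\Pi_{h,r}\cong N$, for some $h$, that maps $\gamma_1,\ldots,\gamma_r$ to $N$-conjugates of these elements. Comparing Schreier's index formula with the Riemann-Hurwitz formula gives $h=g$. It remains to kill the inertia generators at the points outside $S$.
\end{proof}

The passage to positive characteristic in \cite[X, XIII]{SGA1} uses only lifting and specialization. So the description of the maximal prime-to-$p$ quotient of the fundamental group of a curve in characteristic $p$, and the finite generation of its tame fundamental group, now have algebraic proofs as well.

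\section{A characterization of free proalgebraic groups}\label{sec: free}

In this section we show that a free proalgebraic group can be recognized without exhibiting generators.

A \emph{proalgebraic group} $\Gamma$ is an affine group scheme over $k$, and a \emph{quotient map} is a faithfully flat morphism. We write $\Gamma^o$ for the identity component, $\pi_0(\Gamma)$ for the profinite group of components, and $\mathbb X(\Gamma^o)$ for the character group. Representations are finite dimensional, and $H^i(\Gamma,-)$ is rational cohomology. For an abelian group $M$, $D(M)$ is the diagonalizable group with character group $M$.

For finite $m$, the free proalgebraic group $\Gamma_m$ is the tannakian group of $\Rep(F_m)$. The free proalgebraic group $\Gamma_m$ on a set of infinite cardinality $m$ is the limit of those on its finite subsets, where the transition maps kill the surplus generators.

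A \emph{simple datum} for a finite group $A$ is a non-trivial connected adjoint semisimple group $H$ with an action of $A$ that preserves a pinning and is transitive on the simple factors.

\begin{defi}\label{defi: type}
Let $2\le m\le|k|$. A proalgebraic group $\Gamma$ is \emph{of type $m$} if $\dim_kk[\Gamma]\le|k|$ and the following hold.
\begin{enumerate}[\rm(i)]
\item The group $\pi_0(\Gamma)$ is free profinite of rank $m$.
\item For every representation $V$ we have $H^2(\Gamma,V)=0$ and $\dim H^1(\Gamma,V)=(m-1)\dim V+\dim V^\Gamma$.
\item For every isogeny $G'\to G$ of connected reductive groups, every morphism $\Gamma^o\to G$ lifts to $G'$.
\item Every irreducible $\Q$-linear representation of a finite quotient of $\pi_0(\Gamma)$ occurs at least $|k|$ times in $\mathbb X(\Gamma^o)\otimes\Q$.
\item For every finite quotient $A$ of $\pi_0(\Gamma)$ and every simple datum $H$ for $A$, there are $|k|$ quotient maps $\Gamma\to H\rtimes A$ over $A$ whose restrictions to $\Gamma^o$ have distinct kernels.
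\end{enumerate}
\end{defi}

\begin{theo}\label{theo: characterization}
Let $2\le m\le|k|$. A proalgebraic group is isomorphic to $\Gamma_m$ if and only if it is of type $m$.
\end{theo}

The two implications are Propositions~\ref{prop: unique} and~\ref{prop: free type}. Two remarks will help to verify the conditions. Firstly, if $H^1(\Gamma,-)$ is right exact, then $H^2(\Gamma,-)=0$, because every class in $H^2(\Gamma,V)$ vanishes in some larger representation. Secondly, conditions (iii)--(v) and the vanishing of $H^2$ pass to filtered limits along quotient maps, because the data they refer to come from some term of the system.

\subsection{Uniqueness}
Let $U$ be the prounipotent radical of $\Gamma$. We call $L=\Gamma/U$ the \emph{reductive quotient}. It has the same irreducible representations as $\Gamma$.

For any quotient map $E\to\Gamma$ there is a minimal closed subgroup of $E$ mapping onto $\Gamma$. This follows from Zorn's lemma, applied to the Hopf ideals of $k[E]$ that meet $k[\Gamma]$ trivially.

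\begin{lemma}\label{lemma: radical}
Let $\Gamma$ and $\Gamma'$ have the same reductive quotient $L$ and satisfy $H^2=0$. If $\dim H^1(\Gamma,V)=\dim H^1(\Gamma',V)$ for all irreducible $V$, then $\Gamma\cong\Gamma'$.
\end{lemma}
\begin{proof}
We first show that a quotient map $E\to G$ with prounipotent kernel has a section if $H^2(G,-)=0$. We may assume that no proper closed subgroup of $E$ maps onto $G$. If the kernel were non-trivial, it would have an $E$-equivariant quotient that is a non-zero vector group $V$. The resulting extension of $G$ by $V$ splits, and the preimage of a section contradicts minimality.

Taking $G=L$ gives $\Gamma=U\rtimes L$ and $\Gamma'=U'\rtimes L$. For irreducible $V$ we have
$$H^1(\Gamma,V)=(\Hom(U,\mathbb G_a)\otimes V)^L.$$
So the semisimple $L$-modules $\Hom(U,\mathbb G_a)$ and $\Hom(U',\mathbb G_a)$ are isomorphic, and hence $\Gamma/[U,U]\cong\Gamma'/[U',U']$ over $L$. By the first paragraph this lifts to a morphism $\phi\colon\Gamma\to\Gamma'$.

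A morphism of prounipotent groups that is onto on abelianizations is a quotient map. So $\phi$ is a quotient map. Its kernel lies in $U$, so it has a section, and this section is a quotient map for the same reason. Hence $\phi$ is an isomorphism.
\end{proof}

\begin{prop}\label{prop: unique}
Any two proalgebraic groups of type $m$ are isomorphic.
\end{prop}
\begin{proof}
By (ii) and Lemma~\ref{lemma: radical}, it suffices to determine the reductive quotient $L$ of a group $\Gamma$ of type $m$. Put $P=\pi_0(\Gamma)$ and $\mathbb X=\mathbb X(\Gamma^o)$. The group $\mathbb X$ is torsion free, and it is divisible by (iii). So it is a $\Q$-vector space.

Let $(H_\nu)$ be the family of adjoint simple quotients of $\Gamma^o$, indexed by their kernels, and let $\widetilde H_\nu$ be the simply connected covers. The lifts in (iii) are unique, because $\Gamma^o$ is connected. They define a morphism
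$$\psi\colon L^o\longrightarrow D(\mathbb X)\times\prod_\nu\widetilde H_\nu .$$
A connected reductive group maps onto the product of its abelianization and its adjoint group, so $\psi$ is a quotient map. Every algebraic quotient $G$ of $L^o$ admits an isogeny $G'\to G$, where $G'$ is the product of a torus and finitely many $\widetilde H_\nu$. The lift $L^o\to G'$ factors through $\psi$. Hence $\psi$ is an isomorphism.

Choose a pinning of each $H_\nu$. The group $P$ permutes the $H_\nu$ with finite orbits. For an orbit $O$, the group $\Aut(\prod_{\nu\in O}H_\nu)$ is the semidirect product of the inner and the pinned automorphisms. As $L^o$ maps onto $\prod_\nu H_\nu$, the closed subgroup of $L$ that preserves the family of pinnings maps onto $P$. Let $M$ be a minimal closed subgroup of it that still maps onto $P$.

Every algebraic quotient of $M$ has a finite subgroup meeting all components \cite[Lemme 5.11]{BS}. The preimage of this subgroup maps onto $P$, so it equals $M$. Thus $M$ is profinite, and $M\to P$ has a section by (i). Therefore
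$$L\cong\Big(D(\mathbb X)\times\prod_\nu\widetilde H_\nu\Big)\rtimes P,$$
with $P$ preserving the pinnings. This group is determined by the $P$-module $\mathbb X$ and the action of $P$ on the disjoint union $\Delta$ of the Dynkin diagrams of the $H_\nu$.

Since $\dim k[\Gamma]\le|k|$, both $\mathbb X$ and $\Delta$ have cardinality at most $|k|$. By (iv), $\mathbb X$ is the sum of exactly $|k|$ copies of each irreducible discrete $\Q$-linear representation of $P$. By (v), $\Delta$ is the union of exactly $|k|$ copies of each finite Dynkin diagram with a continuous $P$-action that is transitive on components. So $L$ depends only on $m$ and $k$.
\end{proof}

\subsection{Equivariant generation of Lie algebras}
The same lemma will give condition (v) for free groups and for differential equations.

Call a representation $W$ of a finite group $A$ \emph{large} if $\dim W^A\geq2$ and every irreducible representation of $A$ occurs in $W\oplus W^*$. Then
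\begin{equation}\label{eq: large}
(W\otimes M)^A\neq0\quad\text{for every self-dual representation }M\neq0.
\end{equation}
Representations defined over $\Q$ are self-dual, and $\dim_\Q k=|k|$. So a large $W$, viewed as a $\Q[A]$-module, contains every irreducible $\Q[A]$-module $|k|$ times.

For a Lie algebra $\g$, the \emph{coefficients} of $\omega\in W\otimes\g$ are the values of the associated map $W^*\to\g$. Contracting $\omega\otimes\omega$ with the Killing form gives an element $q(\omega)\in\operatorname{Sym}^2W$, which is invariant under isomorphisms of Lie algebras.

\begin{lemma}\label{lemma: generation}
Let $W$ be large and let $\g$ be the Lie algebra of a simple datum for $A$. Then there is an $\omega\in(W\otimes\g)^A$ with $q(\omega)\neq0$ whose coefficients generate $\g$.
\end{lemma}
\begin{proof}
Let $\h$ be a simple factor of $\g$ and $A_1$ its stabilizer. Projection $\omega\mapsto\omega_1$ identifies $(W\otimes\g)^A$ with $(W\otimes\h)^{A_1}$. On the component of $\omega$ in $\sigma\h$, the map $q$ takes the value $\sigma q(\omega_1)$. Consider the following Zariski open conditions:
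\begin{enumerate}[(a)]
\item the coefficients of $\omega_1$ generate $\h$;
\item $\sigma q(\omega_1)\neq q(\omega_1)$, for a given $\sigma\in A\sm A_1$;
\item $q(\omega)\neq0$.
\end{enumerate}
Suppose they all hold. Then the subalgebra generated by the coefficients of $\omega$ maps onto each simple factor. By (b), its image in a sum of two factors is not the graph of an isomorphism, so it is the whole sum. By Goursat's lemma the subalgebra is $\g$. It therefore suffices to satisfy each condition separately.

The group $A_1$ acts on $\h$ by diagram automorphisms. We use \cite[Prop.~8.3]{Kac}: the fixed algebra $\h_0$ is simple, and the other eigenspaces of a diagram automorphism are irreducible modules over its fixed algebra. It follows that $\h$ is the only $A_1$-stable subalgebra that can properly contain $\h_0$. This is clear if $A_1$ acts through a group of order at most two. Otherwise $\h=\h_0\oplus\h_1\oplus\h_2$ is of type $D_4$, graded by triality. A diagram automorphism interchanges $\h_1$ and $\h_2$. If they were abelian, the grading would be a $\Z$-grading and $\h_0$ would have a centre. So $[\h_1,\h_1]=\h_2$ and $[\h_2,\h_2]=\h_1$, as required.

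For (a), choose generators $h_1,h_2$ of $\h_0$, for instance a general element of a Cartan subalgebra and the sum of all root vectors. Choose linearly independent $w_1,w_2\in W^A$. Let $W'$ and $\h'$ be the $A_1$-stable complements of $W^{A_1}$ and $\h_0$. If $\h'\neq0$, then \eqref{eq: large} for $M=\operatorname{Ind}_{A_1}^A\h'$ provides a non-zero $\omega'\in(W'\otimes\h')^{A_1}$. Otherwise put $\omega'=0$. The coefficients of
$$\omega_1=w_1\otimes h_1+w_2\otimes h_2+\omega'$$
form an $A_1$-stable space containing $h_1$, $h_2$ and the coefficients of $\omega'$. So they generate $\h$.

For (b) and (c), choose $h\in\h_0$ that is not isotropic for the Killing form of $\h$. Let $A_2=\langle A_1,\sigma\rangle$. Applying \eqref{eq: large} to the complement of $k[A/A_2]$ in $k[A/A_1]$ gives $W^{A_2}\neq W^{A_1}$. Since also $W^A\neq0$, there is a $w\in W^{A_1}$ with $\sigma w\neq\pm w$. Then $\omega_1=w\otimes h$ satisfies (b). Finally, $\omega_1=w_1\otimes h$ satisfies (c).
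\end{proof}

\subsection{Free proalgebraic groups}
We now complete the proof of Theorem~\ref{theo: characterization}.

\begin{prop}\label{prop: free type}
For $2\le m\le|k|$, the group $\Gamma_m$ is of type $m$.
\end{prop}
\begin{proof}
There are at most $|k|$ representations up to isomorphism, so $\dim k[\Gamma_m]\le|k|$. Condition (i) is clear. A cocycle is given by its values on the generators, almost all zero. So $H^1(\Gamma_m,V)$ is the cokernel of a natural map $V\to V^{\oplus m}$ with kernel $V^{\Gamma_m}$, and (ii) follows.

For the remaining conditions we may assume that $m$ is finite. A morphism from $\Gamma_m^o$ to an algebraic group extends to an open subgroup. This subgroup is the proalgebraic completion of a subgroup of finite index in $F_m$, which is free. Lifting the images of its generators gives (iii).

Let $A=F_m/N$ be finite and put $W=\Hom(N,k)$. Then $(W\otimes V)^A=H^1(F_m,V)$ for every representation $V$ of $A$, so $W$ is large by (ii). The map $\Hom(N,k^\times)\to\mathbb X(\Gamma_m^o)$ has torsion kernel. Since $k^\times\otimes\Q$ has dimension $|k|$, we have $\Hom(N,k^\times)\otimes\Q\cong W$ as $\Q[A]$-modules. This gives (iv).

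For (v), take $\omega$ as in Lemma~\ref{lemma: generation}. View it as an equivariant map $N\to\g$ and extend it to a cocycle $\xi\colon F_m\to\g$. The morphisms $\rho\colon F_m\to H\rtimes A$ over $A$ form the irreducible variety $H^m$. Define a $k[[s]]$-point of it by $\rho_s(x_j)=\exp(s\xi(x_j))\bar x_j$, where $x_j$ are the generators and $\bar x_j$ their images in $A$. For $n\in N$ we have
$$s^{-1}(\Ad\rho_s(n)-1)\equiv\ad\omega(n)\pmod s.$$
By Burnside's theorem, the operators $\ad\omega(n)$ and $A$ generate the algebra $\End(\g)$. So $\Ad\rho_s(F_m)$ spans $\End(\g)\otimes k((s))$. Hence the open subset $\mathcal R\subseteq H^m$ on which $\Ad\rho$ is irreducible is non-empty.

Since $q(\omega)\neq0$, there is an $n\in N$ with $\operatorname{tr}\big((\ad\omega(n))^2\big)\neq0$. Half of this number is the coefficient of $s^2$ in $\operatorname{tr}\Ad\rho_s(n)$. So the function $f(\rho)=\operatorname{tr}\Ad\rho(n)$ is not constant, and on $\mathcal R(k)$ it takes all but finitely many values.

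If $\rho\in\mathcal R(k)$ and $f(\rho)$ is not an algebraic integer, then $\rho(n)$ has infinite order. The Lie algebra of the closure of $\rho(F_m)$ is then a non-zero subrepresentation of $\g$, hence all of $\g$. So $\rho$ defines a quotient map $\Gamma_m\to H\rtimes A$. Its kernel on $\Gamma_m^o$ determines the representation $\Ad\rho$, and so determines $f(\rho)$. This gives $|k|$ distinct kernels.
\end{proof}

\section{Regular singular differential equations}\label{sec: RH}

In this section we show that $\Gamma_S$ satisfies the conditions of Definition~\ref{defi: type} and deduce Theorem~\ref{theo: intro RH}.

\subsection{Connections on curves}
Let $S$ be finite with $d+1$ elements and put $X=\PP_k\sm S$. We identify $\Regsing(k(x),S)$ with the category of vector bundles on $X$ with a regular singular connection, that is, with a connection that extends to a logarithmic connection on $\PP$. We take the fibre functor at a point of $X$.

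We use the formal local theory of connections \cite[Chapter 3]{vdPS}. In particular, regular singular connections are closed under subquotients, tensor constructions and extensions. The finite quotients of $\Gamma_S$ correspond to the Galois covers of $X$, so $\pi_0(\Gamma_S)=\pi_1(X)$.

For a pointed connected cover $f\colon Y\to X$, let $\Gamma_Y\le\Gamma_S$ be the corresponding open subgroup. Its representations are the modules over $f_*\OO_Y$ in $\Rep(\Gamma_S)$, that is, the regular singular connections on $Y$. Let $\overline Y$ be the smooth completion of $Y$, let $D=\overline Y\sm Y$, and put
$$W_Y=H^0(\overline Y,\Omega^1(D)).$$

The following is the usual index formula (cf.\ \cite[II.6]{Del}).

\begin{lemma}\label{lemma: index}
For every $d\geq0$, the group $\Gamma_S$ satisfies condition {\rm(ii)} of Definition~\ref{defi: type} with $m=d$. If $d\geq2$ and $Y\to X$ is Galois with group $A$, then $W_Y$ is a large representation of $A$.
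\end{lemma}
\begin{proof}
Let $(\cE,\nabla)$ correspond to $V$. As $X$ is affine and our category is closed under extensions, $H^1(\Gamma_S,V)$ is the cokernel $H^1_{\dR}(X,\cE)$ of $\nabla$ on global sections. This functor is right exact, so $H^2=0$.

Choose a logarithmic extension $\overline\cE$. After twisting by a large multiple of $S$, no residue has an eigenvalue in $\Z_{>0}$. On poles of exact order $j\geq1$, the connection acts as the residue minus $j$, which is invertible. So the complex $\overline\cE\to\overline\cE\otimes\Omega^1(S)$ computes the de Rham cohomology of $\cE$. Since $\Omega^1(S)$ has degree $d-1$, the Riemann-Roch theorem shows that the Euler characteristic is $(1-d)\dim V$. This proves (ii).

The same argument for the trivial connection on $Y$ gives an exact sequence
$$0\to W_Y\to H^1_{\dR}(Y)\to H^1(\overline Y,\OO).$$
By Serre duality, the last term is a quotient of $W_Y^*$. For a representation $V\neq0$ of $A$ we have $(H^1_{\dR}(Y)\otimes V)^A=H^1(\Gamma_S,V)\neq0$. So every irreducible representation occurs in $W_Y\oplus W_Y^*$. Finally, $W_Y^A$ contains $W_X$, which has dimension $d\geq2$.
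\end{proof}

To bound differential Galois groups from below, we use the residue theorem. Let $G$ be an algebraic group with Lie algebra $\g$ and let $\eta\in W_Y\otimes\g$. The tensor functor $V\mapsto(\OO_Y\otimes V,\mathrm d+\eta)$ defines a morphism $\rho_\eta\colon\Gamma_Y\to G$.

\begin{lemma}\label{lemma: residue}
Let $M\subseteq k$ be the $\Q$-span of the eigenvalues of the residues of $\eta$ in a faithful representation of $G$. If $M\cap\Q=0$, then the Lie algebra of $\rho_\eta(\Gamma_Y)$ contains the coefficients of $\eta$.
\end{lemma}
\begin{proof}
By Chevalley's theorem, $\rho_\eta(\Gamma_Y)$ is the stabilizer of a line $\ell$ in a representation $V$ of $G$. This line is the fibre at the base point of a subconnection of $\OO_Y\otimes V$. Extend the latter to a line subbundle $\mathcal L$ of $\OO_{\overline Y}\otimes V$.

The induced connection on $\mathcal L$ is logarithmic. Its residues are eigenvalues of residues of $\eta$ on $V$, so they lie in $M$. Their sum is $-\deg\mathcal L$, and so $\deg\mathcal L=0$. A line subbundle of degree zero of a trivial bundle is constant. Hence $\mathcal L=\OO\otimes\ell$, and the coefficients of $\eta$ preserve $\ell$.
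\end{proof}

\subsection{Proof of the Riemann-Hilbert correspondence}
We can now verify all the conditions.

\begin{prop}\label{prop: GammaS type}
If $S$ has $d+1\geq3$ elements, then $\Gamma_S$ is of type $d$.
\end{prop}
\begin{proof}
There are only $|k|$ differential equations over $k(x)$, so $\dim k[\Gamma_S]\le|k|$. Condition (i) is Theorem~\ref{theo: RET}, and (ii) is Lemma~\ref{lemma: index}.

(iii) A morphism $\Gamma_S^o\to G$ extends to some $\Gamma_Y$, and so defines a pointed $G$-torsor with connection on $Y$. Let $Z$ be the kernel of $G'\to G$, a finite central subgroup of order $e$, say. As $Y$ is an affine curve, $H^2_{\text{\'et}}(Y,Z)=0$ by Tsen's theorem and the divisibility of $\operatorname{Pic}(Y)$. So the pointed torsor lifts to $G'$, and the connection lifts because $G'\to G$ is \'etale.

If $V$ is an irreducible representation of $G'$, then $V^{\otimes e}$ comes from $G$, so its connection is regular singular. A non-zero exponential part $p$ in the formal decomposition of the connection of $V$ would give the non-zero exponential part $ep$ for $V^{\otimes e}$. So the connection of $V$ is regular singular too, and we obtain a lift $\Gamma_Y\to G'$.

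(iv) Let $Y\to X$ be Galois with group $A$. Sending $\omega$ to the character of $(\OO_Y,\mathrm d+\omega)$ gives an equivariant additive map $W_Y\to\mathbb X(\Gamma_S^o)$. If $\omega$ is in the kernel, its character has finite order, so a non-zero integer multiple of $\omega$ is $\mathrm df/f$ with $f\in\OO(Y)^\times$. Since $\OO(Y)^\times/k^\times$ is finitely generated, the kernel has finite dimension over $\Q$. As $W_Y$ is large, (iv) follows.

(v) Let $H$ be a simple datum for $A$ and take $\omega\in(W_Y\otimes\g)^A$ as in Lemma~\ref{lemma: generation}. For $\lambda\in k$ and a representation $V$ of $H\rtimes A$, the connection $(\OO_Y\otimes V,\mathrm d+\lambda\omega)$ is $A$-equivariant and descends to $X$. So $\rho_{\lambda\omega}$ extends to a morphism $\Gamma_S\to H\rtimes A$ over $A$.

Let $k_0$ be the field generated by the eigenvalues of the residues of $\omega$ in the adjoint representation. It is finitely generated, so $k$ has a $k_0$-basis $\{1\}\sqcup\Lambda$ with $|\Lambda|=|k|$. For $\lambda\in\Lambda$, Lemma~\ref{lemma: residue} shows that our morphism is a quotient map.

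Let $\lambda\neq\mu$ in $\Lambda$. The coefficients of $\eta=(\lambda\omega,\mu\omega)$ generate a subalgebra of $\g\oplus\g$ that maps onto both summands. It is not the graph of an automorphism, because $\lambda^2q(\omega)\neq\mu^2q(\omega)$. By Lemma~\ref{lemma: residue} for $G=H\times H$, the image of $\rho_\eta$ has dimension greater than $\dim H$. So $\rho_{\lambda\omega}$ and $\rho_{\mu\omega}$ have distinct kernels on $\Gamma_S^o$.
\end{proof}

\begin{theo}\label{theo: RH}
For every non-empty $S\subseteq\PP(k)$, the group $\Gamma_S$ is isomorphic to the free proalgebraic group on a set of cardinality $|S|-1$.
\end{theo}
\begin{proof}
If $|S|=1$, Lemma~\ref{lemma: index} forces $V^{\Gamma_S}=V$ for all $V$, so $\Gamma_S=1$.

If $|S|=2$, we may assume that $S=\{0,\infty\}$. An irreducible connection has a logarithmic extension with non-zero global sections. These form a finite dimensional space stable under $\nabla_{x\,\mathrm d/\mathrm dx}$. An eigenvector shows that the connection is $(\OO,\mathrm d+a\,\mathrm dx/x)$, with $a\in k$ unique modulo $\Z$. So the reductive quotient of $\Gamma_S$ is $D(k/\Z)$, while that of $\Gamma_1$ is $D(k^\times)$. The groups $k/\Z$ and $k^\times$ are isomorphic, being divisible of rank $|k|$ with torsion subgroup $\Q/\Z$. Lemmas~\ref{lemma: radical} and~\ref{lemma: index} now give $\Gamma_S\cong\Gamma_1$.

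If $3\le|S|<\infty$, combine Proposition~\ref{prop: GammaS type} with Theorem~\ref{theo: characterization}.

Finally, let $S$ be infinite and fix $s_0\in S$. Then $\Gamma_S=\varprojlim\Gamma_{S'}$, where $S'$ runs through the finite subsets of $S$ containing $s_0$ with $|S'|\geq3$. We show that $\Gamma_S$ is of type $|S|$. As before, $\dim k[\Gamma_S]\le|k|$. By the remarks after Theorem~\ref{theo: characterization}, only (i) and the dimension of $H^1$ need to be checked.

For $V\neq0$, the space $H^1(\Gamma_S,V)$ is the union of the finite dimensional spaces $H^1(\Gamma_{S'},V)$, so its dimension is at most $|S|$. By Lemma~\ref{lemma: index}, for almost all $s\in S$ it contains the class of an extension that is singular at $s$. Each class has only finitely many singularities, so fewer than $|S|$ classes cannot span it.

For (i) we use A.~Douady's compactness argument \cite{Dou}. Consider the generating tuples $(\gamma_s)_{s\in S'\sm\{s_0\}}$ of $\pi_1(\PP\sm S')$ in which $\gamma_s$ generates an inertia group at $s$. They form a profinite set, which is non-empty by Theorem~\ref{theo: RET}. Each such tuple is a basis, because finitely generated profinite groups are Hopfian. As $S'$ varies, these sets form an inverse system. A point of the limit exhibits $\pi_0(\Gamma_S)$ as the free profinite group on $S\sm\{s_0\}$.
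\end{proof}

\subsection{Future work}
Our proof of Theorem~\ref{theo: RET} uses an involution of the base field, so it reaches characteristic $p$ only by lifting. We do not know a proof of the prime-to-$p$ statement that stays in characteristic $p$.

The isomorphism in Theorem~\ref{theo: RH} is not canonical. Unlike Theorem~\ref{theo: RET}, our argument does not produce free generators that lie in the local groups at the singular points. It would be interesting to obtain such generators by doubling the singularities of a differential equation directly. This would require an algebraic substitute for isomonodromic deformation in Proposition~\ref{prop: compare}.

\begin{thebibliography}{vdPS03}

\bibitem[BE08]{BE} N.~Borne and M.~Emsalem, \emph{Note sur la d\'etermination alg\'ebrique du groupe fondamental pro-r\'esoluble d'une courbe affine}, J. Algebra 320 (2008).

\bibitem[BS64]{BS} A.~Borel and J.-P.~Serre, \emph{Th\'eor\`emes de finitude en cohomologie galoisienne}, Comment. Math. Helv. 39 (1964).

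\bibitem[BW26]{BW} J.~Bell and M.~Wibmer, \emph{A Gasch\"utz Lemma for linear algebraic groups with applications to the Riemann-Hilbert correspondence}, arXiv:2610.38919.

\bibitem[Del70]{Del} P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem[Dou64]{Dou} A.~Douady, \emph{D\'etermination d'un groupe de Galois}, C. R. Acad. Sci. Paris 258 (1964).

\bibitem[Dri18]{Dri} V.~Drinfeld, \emph{On the pro-semisimple completion of the fundamental group of a smooth variety over a finite field}, Adv. Math. 327 (2018).

\bibitem[FD90]{FD} M.~Fried and P.~D\`ebes, \emph{Rigidity and real residue class fields}, Acta Arith. 56 (1990).

\bibitem[Har87]{Har} D.~Harbater, \emph{Galois coverings of the arithmetic line}, in: Number Theory (New York, 1984--1985), Lecture Notes in Math. 1240, Springer, 1987.

\bibitem[Har05]{Hart} J.~Hartmann, \emph{On the inverse problem in differential Galois theory}, J. Reine Angew. Math. 586 (2005).

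\bibitem[HH10]{HH} D.~Harbater and J.~Hartmann, \emph{Patching over fields}, Israel J. Math. 176 (2010).

\bibitem[HHK15]{HHK} D.~Harbater, J.~Hartmann and D.~Krashen, \emph{Local-global principles for torsors over arithmetic curves}, Amer. J. Math. 137 (2015).

\bibitem[HJ00]{HJ} D.~Haran and M.~Jarden, \emph{The absolute Galois group of $C(x)$}, Pacific J. Math. 196 (2000).

\bibitem[HK90]{HK} R.~Huber and M.~Knebusch, \emph{A glimpse at isoalgebraic spaces}, Note Mat. 10 (1990).

\bibitem[HKS71]{HKS} A.~H.~M.~Hoare, A.~Karrass and D.~Solitar, \emph{Subgroups of finite index of Fuchsian groups}, Math. Z. 120 (1971).

\bibitem[Kac90]{Kac} V.~Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

\bibitem[LM82]{LM} A.~Lubotzky and A.~Magid, \emph{Cohomology of unipotent and prounipotent groups}, J. Algebra 74 (1982).

\bibitem[LO10]{LO} M.~Lieblich and M.~Olsson, \emph{Generators and relations for the \'etale fundamental group}, Pure Appl. Math. Q. 6 (2010).

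\bibitem[Pop94]{Pop} F.~Pop, \emph{$\frac12$ Riemann existence theorem with Galois action}, in: Algebra and Number Theory (Essen, 1992), de Gruyter, 1994.

\bibitem[Sa\"{\i}97]{Sai} M.~Sa\"{\i}di, \emph{Rev\^etements mod\'er\'es et groupe fondamental de graphe de groupes}, Compositio Math. 107 (1997).

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[vdPS03]{vdPS} M.~van der Put and M.~Singer, \emph{Galois theory of linear differential equations}, Springer, 2003.

\bibitem[Wib24]{Wib} M.~Wibmer, \emph{Regular singular differential equations and free proalgebraic groups}, Bull. Lond. Math. Soc. 56 (2024).

\end{thebibliography}
\end{document}
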